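\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{claim}{Claim}

\newcommand{\BH}{\mathbb H}
\newcommand{\BT}{\mathbb T}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CG}{\mathcal G}
\newcommand{\CT}{\mathcal T}
\newcommand{\D}{\partial}
\newcommand{\PSL}{\mathrm{PSL}_2\mathbb C}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{Geometric limits of Kleinian groups of bounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Biringer and Souto proved that the geometric limit of an algebraically convergent sequence of discrete representations into $\PSL$ is finitely generated if it has no parabolics. We dispense with algebraic convergence and replace the other hypothesis by the optimal one: a discrete geometric limit of torsion-free Kleinian groups of bounded rank is finitely generated if and only if it has finitely many cusps.
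\end{abstract}
\maketitle

\section{Introduction}

In this paper a \emph{Kleinian group} is a discrete, torsion-free subgroup of $\PSL$, and its \emph{rank} is the least size of a generating set. Let $\CG_k$ be the set of non-elementary Kleinian groups that are \emph{geometric limits}, that is, limits in the Chabauty topology, of Kleinian groups of rank at most $k$. We determine which groups in $\CG_k$ are finitely generated. Elementary Kleinian groups have rank at most two, so nothing is lost by ignoring them.

Geometric limits often acquire new cusps, as in the examples of Kerckhoff--Thurston \cite{KT} and Brock \cite{Brock}. Thurston \cite{Th} and Bonahon--Otal \cite{BO} used infinitely many new cusps to produce infinitely generated limits of surface groups. On the other hand, Anderson--Canary \cite{AC} and Evans \cite{Evans} showed that the algebraic and geometric limits of faithful representations agree when no new parabolics appear. Biringer and Souto found that this fails for unfaithful representations, and proved the following substitute.

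\begin{theorem}[Biringer--Souto \cite{BS}]\label{BS}
Let $(\rho_i)$ be an algebraically convergent sequence of representations of a finitely generated group onto non-elementary Kleinian groups, and suppose that the images converge geometrically to $G$. If $G$ has no parabolics, it is finitely generated.
\end{theorem}

They also allow parabolics, provided that each of them is a limit of parabolics. Without algebraic convergence, we know of two general results. Ohshika and Soma \cite{OS} classified the geometric limits of Kleinian surface groups. The decomposition theorem of Biringer--Souto \cite{BS2} controls limits of manifolds of bounded rank whose injectivity radii are uniformly bounded from below. We need none of these restrictions:

\begin{theorem}\label{main}
A group $G\in\CG_k$ is finitely generated if and only if $\BH^3/G$ has finitely many cusps.
\end{theorem}

The bound on the rank is needed, since every Kleinian group is a limit of its finitely generated subgroups. The `only if' direction is Sullivan's finiteness theorem \cite{Sullivan}. We deduce the other direction from a local statement that applies to every group in $\CG_k$. Write $N=\BH^3/G$, and let $N_0$ be the complement in $N$ of the cusps.

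\begin{theorem}\label{ends}
Let $G\in\CG_k$. An end of $N_0$ is tame if and only if it has a neighborhood meeting only finitely many components of $\D N_0$. In that case it has a neighborhood $\Sigma\times[0,\infty)$ with $|\chi(\Sigma)|$ bounded in terms of $k$.
\end{theorem}

Along the way we show that the Bers area inequality, which is an equality for Schottky groups, survives in the limit.

\begin{theorem}\label{area}
For every $G\in\CG_k$, finitely generated or not, the conformal boundary $\Omega(G)/G$ has hyperbolic area at most $4\pi(k-1)$.
\end{theorem}

We do not obtain a bound on the rank of $G$ in Theorem \ref{main}.

The proof of Theorem \ref{BS} starts from the algebraic limit. In our setting all generators may escape to infinity, so the rank has to be used differently. After recalling some background in section \ref{sec:prelim}, we explain in section \ref{sec:barriers} how to straighten surfaces in the complement of certain polyhedral obstacles. This is a variant of the shrinkwrapping of Calegari--Gabai \cite{CG} and Soma \cite{Soma}. In section \ref{sec:bisect} we use it to bisect subsets of convex cores by surfaces of bounded area, and we prove Theorem \ref{area}. In section \ref{sec:sections} we obtain surfaces of bounded topology exiting a given end. As in \cite{BS}, we then minimize an Euler characteristic. If the end violates Theorem \ref{ends}, the minimizers turn out to be quasi-Fuchsian and far apart. In section \ref{sec:closed} we turn them into closed surfaces that remain incompressible in the approximating manifolds. In section \ref{sec:proof} this contradicts a form of the acylindrical accessibility of Sela \cite{Sela} and Weidmann \cite{Weidmann}, which is proved in the appendix.

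\section{Preliminaries}\label{sec:prelim}

All 3-manifolds are orientable. We write $\Lambda(G)$ for the limit set of $G$, $\Omega(G)$ for its complement, and $CC(N)$ for the convex core of $N=\BH^3/G$.

\subsection{Cusps, tubes and ends}
Fix $\epsilon>0$ so small that, for every Kleinian group $G$, the components of
$$\{y\in\BH^3 \mid d(y,gy)<\epsilon\text{ for some }g\in G\setminus\{1\}\}$$
are horoballs and metric neighborhoods of geodesics, at distance at least $10$ from each other. Their projections are the \emph{cusps} and \emph{tubes} of $N$. The boundary of $N_0$ consists of tori and open annuli. An end of $N_0$ is \emph{tame} if it has a neighborhood $\Sigma\times[0,\infty)$, with $\Sigma$ a compact surface, that meets $\D N_0$ in $\D\Sigma\times[0,\infty)$.

Let $d_0$ be the pseudo-metric on $N$ in which only the length of a path outside the tubes is counted. Tubes are relatively compact, locally finite and uniformly separated, so $d_0$-bounded sets are relatively compact.

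For a connected set $X\subset N$, let $G_X\subset G$ be the image of $\pi_1X$. Let $\hull(X)$ be the intersection of $N_0$ with the projection of the convex hull of $\Lambda(G_X)$. It is compact if $G_X$ is geometrically finite. An \emph{accidental parabolic} of a properly embedded surface in $N_0$ is a non-peripheral loop on it that is parabolic in $G$.

\subsection{Geometric convergence}
If $G_i\to G$ geometrically, there are embeddings $\phi_i$ of larger and larger compact subsets of $N$ into $M_i=\BH^3/G_i$, whose lifts converge smoothly to the identity of $\BH^3$. We count cocompact groups as convex cocompact.

\begin{theorem}[Density]\label{density}
Every finitely generated non-elementary Kleinian group is a geometric limit of convex cocompact groups that are quotients of it.
\end{theorem}

Indeed, such a group is a strong limit of geometrically finite groups \cite{NS,Ohshika,BrS}. These can be taken without rank one cusps \cite[\S5]{BBES}, and their rank two cusps can be removed by long Dehn fillings \cite{BO,Comar}.

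\emph{From now on we fix $G\in\CG_k$, and convex cocompact groups $G_i$ of rank at most $k$ converging to $G$.} They exist by Theorem \ref{density} and a diagonal argument.

\subsection{Tameness and coverings}
The first of the following two theorems was deduced by Long and Reid from the tameness theorem \cite{Agol,CG}; see \cite[\S9]{CanS}. The second combines Bonahon's theorem \cite{Bonahon} with the covering theorem of Thurston and Canary \cite{CanC}.

\begin{theorem}\label{simon}
If $U$ is the interior of a compact irreducible 3-manifold, then every cover of $U$ with finitely generated fundamental group is the interior of a compact 3-manifold.
\end{theorem}

\begin{theorem}\label{covering}
Suppose that $N$ has infinite volume. Let $T\subset N_0$ be a compact, connected, orientable, properly embedded, $\pi_1$-injective surface with $G_T$ geometrically infinite. Then there are a $\pi_1$-injective subsurface $P\subset T$, with $\chi(P)<0$ and with parabolic boundary curves, and a neighborhood $\Sigma\times[0,\infty)\subset\hull(P)$ of a tame end of $N_0$, such that $P$ is homotopic to a finite covering of $\Sigma$.
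\end{theorem}

\subsection{Products}
Besides the loop and annulus theorems we use two facts about an irreducible 3-manifold $Y$ and a compact, connected, $\pi_1$-injective surface $\Sigma\subset\D Y$ with $\chi(\Sigma)<0$.
\begin{itemize}
\item[(P1)] If $Y$ is compact and $\pi_1\Sigma\to\pi_1Y$ is onto, then $(Y,\Sigma)\cong(\Sigma\times[0,1],\Sigma\times0)$; see \cite[Theorem 10.2]{Hempel}.
\item[(P2)] If a finite cover of $\Sigma$ is homotopic into a compact $\pi_1$-injective surface $T\subset\D Y\setminus\Sigma$, then $Y$ contains an embedded $\Sigma\times[0,1]$ with $\Sigma\times0=\Sigma$ and $\Sigma\times1\subset T$. This is a case of the enclosing property of the characteristic submanifold \cite{Jaco}.
\end{itemize}

\subsection{Perimeter}
Length and area mean Hausdorff measure. We refer to \cite{AFP} for sets of finite perimeter. The perimeter $\Per(E)$ is at most the area of the frontier of $E$. It is subadditive and lower semicontinuous, and sets of bounded perimeter form a compact family in $L^1_{loc}$. Bounded sets in $\BH^3$ satisfy $\vol(E)\le\frac12\Per(E)$.

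\section{Barriers}\label{sec:barriers}

Let $V$ be a hyperbolic 3-manifold, possibly incomplete. A \emph{cell} in $V$ is the image of the convex hull $P$ of a finite subset of $\BH^3$ under a local isometry defined near $P$. Its \emph{vertices} are the images of the extreme points of $P$. A \emph{barrier} is a locally finite union of cells, all of whose vertices lie in the interior of the union. Note that $\BH^3$ contains no non-empty compact barrier, since an extreme point of its convex hull would be a vertex outside the interior.

The next lemma is an elementary case of the principle, due to Shefel and to Alexander--Berg--Bishop, that two-convex domains inherit upper curvature bounds; see \cite{AKP}.

\begin{lemma}\label{cat}
Let $Z$ be a barrier in a complete hyperbolic 3-manifold $M$, let $V$ cover a component of $M\setminus Z$, and let $B\subset V$ be a compact barrier. Every compact subset of $V\setminus B$ lies in an open set $R\subset V\setminus B$ with the following properties. The completion $\bar R$ of its path metric is locally compact and locally $\mathrm{CAT}(-1)$, and the inclusion extends to a $1$-Lipschitz map $\bar R\to V\setminus B$. If $Z=\emptyset$, we may assume that $R$ contains all points at distance at least $1$ from $B$.
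\end{lemma}

\begin{proof}
Triangulate all cells without adding vertices. Replace each simplex by a tetrahedron that contains it in its interior and whose vertices are close to the old ones. If the changes are small enough, we obtain barriers $Z'\supset Z$ and $B'\supset B$ such that $B'$, the preimage of $Z'$ and the given compact set are disjoint. Let $R$ be the complement in $V$ of the first two sets.

Choose the new vertices generically. Then, among all lifts of the tetrahedra to $\BH^3$, distinct edges meet only at vertices. (For an edge and its translate by $g\ne1$, note that the lines through a pair $y,gy$ form a $3$-dimensional family in the $4$-dimensional space of lines.) So a frontier point of $R$ lies on no vertex and on at most one edge. In a small ball about it, $R$ therefore has the form $C\cap(H_1\cup H_2)$, with $C$ open and convex and $H_1,H_2$ open half-spaces. This is a union of two open convex sets. Its completion consists of their closures, which are either kept apart or glued along their convex intersection. Reshetnyak's gluing theorem \cite[II.11.1]{BH} concludes the proof.
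\end{proof}

The universal cover of each component of $\bar R$ is $\mathrm{CAT}(-1)$. By Reshetnyak's majorization theorem \cite{Res}, a geodesic triangle in it bounds a $1$-Lipschitz image of its comparison triangle in $\BH^2$. Thus a map to $\bar R$ from a surface triangulated with $t$ triangles can be \emph{straightened}: it is homotopic, relative to the vertices, to a map with geodesic edges whose image has area at most $\pi t$.

\section{Bisecting convex cores}\label{sec:bisect}

Set $A=4\pi(k+8)$. We say that $E$ \emph{bisects} $W$ if
$$\tfrac13\vol(W)\le\vol(E\cap W)\le\tfrac23\vol(W).$$
The following tool is our first use of the rank. The constants are not optimized.

\begin{prop}\label{bisect}
Let $M=\BH^3/\Gamma$ be convex cocompact, with $\Gamma$ of rank at most $k$. Every compact set $W\subset\inte CC(M)$ with $\vol(W)>40$ is bisected by a set of perimeter at most $A$.
\end{prop}

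\begin{proof}
Suppose not, and call $E$ \emph{light} if $\vol(E\cap W)<\frac13\vol(W)$. Then
\begin{equation}\label{gap}
\Per(E)\le A\ \text{ and }\ \vol(E\cap W)\le\tfrac23\vol(W)\quad\Longrightarrow\quad E\text{ is light.}
\end{equation}
We will cover $W$ one cell at a time, and show that at every stage the cells lie in a light set.

Let $x$ be an interior point of the convex hull of $\Lambda(\Gamma)$. The convex hull of $\Gamma x$ contains all such interior points. By Steinitz's theorem, each of them is interior to the convex hull of at most six points of $\Gamma x$. Let $P_0$ be such a polyhedron for $x$ itself. Adding the corresponding elements to a generating set, we obtain a generating set $\mathcal S$ with at most $m=k+6$ elements. Also, $W$ is covered by the projections of finitely many tetrahedra with vertices in $\Gamma x$, each having $x$ as a vertex.

Form a list $P_1,\dots,P_n$ as follows. First come the possibly degenerate triangles spanned by $x,gx,gsx$, where $s\in\mathcal S^{\pm1}$ and $g$ runs through a large ball in $\Gamma$ in order of word length. Then come the tetrahedra. Let $K_j\subset M$ be the projection of the union of $P_0,\dots,P_j$ and the segments $[x,sx]$, $s\in\mathcal S$. Then $W\subset K_n$.

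Suppose that $U\supset K_j$ is open and connected. Let $V\to U$ be the based cover corresponding to the subgroup of $\pi_1U$ generated by the projections of the segments $[x,sx]$. By induction along the list, every edge of $P_1,\dots,P_j$ lifts to a closed loop at the base point of $V$. So all segments and cells lift to $V$ with their vertices at the base point, which is interior to the lift of $P_0$. Thus
\begin{equation}\label{lift}
V\text{ contains a compact connected barrier }B\text{ projecting onto }K_j.
\end{equation}

\begin{claim}
Each $K_j$ lies in the interior of a light compact set $L_j$ with $\Per(L_j)\le4\pi m$.
\end{claim}

For $j=n$ this is absurd, so it suffices to prove the claim. Since $\D P_0$ is a union of at most eight triangles, a small neighborhood of $K_0$ has perimeter less than $8\pi$ and volume less than $4\pi<40/3$. This settles the case $j=0$. Given $L_{j-1}$, add to it the projection of a small neighborhood of $P_j$, which has perimeter less than $4\pi$ and volume less than $2\pi$. The resulting set $L$ has perimeter at most $A-1$, and it is light by \eqref{gap}. It remains to reduce the perimeter.

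\medskip\noindent\textbf{Constructing a barrier.}
Let $M'$ be a compact metric neighborhood of $CC(M)$ with $L$ in its interior, and let $\lambda=1/\vol(M')$. Among the sets $E$ with $L\subset E\subset M'$ and $\vol(E\cap W)\le\frac12\vol(W)$, choose one minimizing $\Per(E)-\lambda\vol(E)$. Comparison with $L$ gives $\Per(E)\le A$. So $E$ is light, and the volume constraint is not active. Let $Z_1$ be the set of points all of whose neighborhoods meet $M\setminus E$ in positive volume. It is closed and disjoint from $K_j$, and its complement is light.

We assert that each $z\in Z_1$ is interior to the convex hull of $Z_1\cap D$, for every small closed ball $D$ about $z$. If $z\notin\inte M'$, this follows from the strict convexity of $M'$. Otherwise we may assume that $D\subset M'$. If the assertion fails, then $Z_1\cap D$ lies on one side of a plane through $z$. On the other side, take the plane at distance $s<\lambda/4$ from the first whose common perpendicular with it passes through $z$. Let $u$ be the signed distance from the new plane, with $u(z)=s$.

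On $Z_1\cap D$ we have $u\ge s$, with equality only at $z$. So for small $\eta\in(0,s)$, the set $D_\eta=D\cap\{u<s+\eta\}$ meets $Z_1$ away from $\D D$, and $\vol(D_\eta\setminus E)>0$. For almost every such $\eta$, the divergence theorem for $\nabla u$ on $D_\eta\setminus E$ gives
$$\Per(E\cup D_\eta)-\Per(E)\le\int_{D_\eta\setminus E}2\tanh u<\lambda\vol(D_\eta\setminus E).$$
This contradicts the choice of $E$, and proves the assertion.

We can therefore cover $Z_1$ by the interiors of a locally finite family of small cells with vertices in $Z_1$. Their union is a barrier $Z$ disjoint from $K_j$. Let $U$ be the component of $M\setminus Z$ containing $K_j$. It is light. As a relatively compact component of the complement of a polyhedron, it is the interior of a compact manifold. It is also irreducible: a sphere in $U$ bounds a ball in $M$, and the part of $Z$ in this ball lifts to a compact barrier in $\BH^3$, so it is empty.

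\medskip\noindent\textbf{Reducing the perimeter.}
Let $B\subset V$ be as in \eqref{lift}. By Theorem \ref{simon}, $B$ lies in the interior of a compact core $C$ of $V$. The total genus of $\D C$ is at most $b_1(C)\le m$. Straighten $\D C$ using Lemma \ref{cat}, with $4g-2$ triangles for a component of genus $g\ge1$, and contract any spheres. The image $\Sigma$ has area at most $4\pi m$. Since the homotopy avoids $B$, the component of $V\setminus\Sigma$ containing $B$ is relatively compact. Let $L_j\subset U$ be the projection of its closure. Coverings are open, so the frontier of $L_j$ lies in the projection of $\Sigma$. This proves the claim.
\end{proof}

Pass to a subsequence so that the sets $\Lambda(G_i)$ have a Hausdorff limit $\Lambda_\infty$. This set is $G$-invariant and contains $\Lambda(G)$. Its convex hull projects to a set $C_\infty\supset CC(N)$. If $W\subset\inte C_\infty$ is compact, then $\phi_i(W)\subset\inte CC(M_i)$ for large $i$. Pulling back the sets given by Proposition \ref{bisect} and taking a limit, we obtain:

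\begin{cor}\label{bisect2}
Every compact set $W\subset\inte C_\infty$ with $\vol(W)>40$ is bisected by a subset of $N$ of perimeter at most $A$.\qed
\end{cor}

\begin{proof}[Proof of Theorem \ref{area}]
We first show that $\Lambda_\infty\cap\Omega(G)$ has measure zero. Otherwise, follow a geodesic ray to one of its density points. The injectivity radius of $N$ tends to infinity along the ray, and the visual measure of $\Lambda_\infty$ tends to $1$. So $\inte C_\infty$ contains embedded balls $D_r$ of arbitrarily large radius $r$. Let $E$ bisect the concentric ball $D_{r-1}$, with $\Per(E)\le A$. For some $t\in(r-1,r)$, the trace of $E$ on the sphere $\D D_t$ has perimeter at most $A$. After possibly replacing $E$ by its complement, this trace has area at most $A^2$. Then $\vol(E\cap D_t)\le(A+A^2)/2$, which is impossible for large $r$.

It now suffices to bound the area of a compact set $Q\subset\Omega(G)\setminus\Lambda_\infty$ that injects into $\Omega(G)/G$. For large $i$ we have $Q\subset\Omega(G_i)$, and the nearest point projections of $Q$ to the convex hulls of $\Lambda(G_i)$ stay in a compact set. Hence nontrivial elements $g_i\in G_i$ with $g_iQ\cap Q\ne\emptyset$ would subconverge to such an element of $G$. Thus $Q$ injects into $\Omega(G_i)/G_i$, which has area $4\pi|\chi(M_i)|\le4\pi(k-1)$. By the theorems of Montel and Hurwitz, the lower limit of the Poincar\'e densities of $\Omega(G_i)$ on $Q$ is at least the density of $\Omega(G)$. Fatou's lemma finishes the proof.
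\end{proof}

\begin{cor}\label{dichotomy}
Every end of $N_0$ either has a neighborhood contained in $\inte CC(N)$, or is tame with $|\chi(\Sigma)|\le2k-2$.
\end{cor}

\begin{proof}
The conformal boundary has finite type. By Ahlfors' lemma on punctures \cite{Ahlfors}, which does not require finite generation, each puncture has a neighborhood $\{\operatorname{Im}z>y\}/(z\mapsto z+1)$ in suitable coordinates. For large $y$, the nearest point retraction sends this neighborhood into the corresponding cusp. So the frontier of $CC(N)$ meets $N_0$ in a compact set. Choose a collar of the conformal boundary that, over these neighborhoods, consists of all points of the upper half-space below the cusp. In $N_0$ this collar is a union of product neighborhoods of ends, one for each component of the conformal boundary. It contains all of $N_0\setminus CC(N)$ except for a relatively compact set.
\end{proof}

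\section{Sections of an end}\label{sec:sections}

Let $e$ be an end of $N_0$ with a neighborhood that lies in $\inte CC(N)$ and meets finitely many components of $\D N_0$. There are arbitrarily large compact connected submanifolds $K\subset N_0$, with $G_K$ non-abelian, such that the component $O$ of $N_0\setminus K$ containing $e$ has the following form. It lies in $\inte CC(N)$, and $O\cap\D N_0$ consists of finitely many essential annuli tending to $e$. We call these annuli \emph{sleeves}. Fix a proper ray $\tau$ from a point of $K$ to $e$, at distance at least $1$ from all cusps and tubes.

\begin{lemma}
If $K$ is large enough, every compact connected properly embedded surface in $O$ separates $N_0$.
\end{lemma}

\begin{proof}
Otherwise there are, for every $n$, surfaces $S_1,\dots,S_n\subset O$ and loops $\gamma_1,\dots,\gamma_n$ such that $S_j$ crosses $\gamma_j$ once and misses $\gamma_1,\dots,\gamma_{j-1}$. Use coefficients in $\BZ/2$, and let $m$ be the number of sleeves. In the span of the classes $[S_j]$, a subspace of dimension at least $n-m$ comes from $H_2(N_0)$. Its pairing with the loops is preserved by $\phi_i$ for large $i$. Hence $n-m\le\dim H_1(M_i)\le k$, a contradiction.
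\end{proof}

A \emph{section} is a compact connected properly embedded surface $S\subset O$ that has odd intersection number with $\tau$. It divides $N_0$ into closed pieces $X_S\supset K$ and $O_S$, the second being a neighborhood of $e$. Every sphere, disc, torus or annulus in $N_0$ cuts off a compact piece whose fundamental group has abelian image in $G$. So sections have $\chi(S)<0$. We say that \emph{far} sections have a property if all sections disjoint from some compact set have it. For instance, a given compact subset of $N_0$ lies in $X_S$ for far $S$.

\begin{prop}\label{exist}
There is $C=C(k)$ such that every compact set $Q\supset K$ is disjoint from some section with first Betti number at most $C$.
\end{prop}

\begin{proof}
We first replace an arbitrary set $E\subset N$ with $\Per(E)\le A$ by a submanifold. Let $N_1$ be the complement of the cusps and tubes, let $\delta=\epsilon/100$, and take a maximal $\delta$-separated net in $N_1$. Color a point of the net black if $E$ fills at least half of the $\delta$-ball about it, and white otherwise. Call it \emph{bad} if $E$ fills between $\frac1{10}$ and $\frac9{10}$ of that ball, or if a point of the other color lies within distance $5\delta$. By the relative isoperimetric inequality in $6\delta$-balls, the number of bad points is bounded in terms of $k$.

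Let $Y$ be a union of closed balls about the black points, with generic radii in $(\delta,2\delta)$. A net point that is not bad lies in $Y$ exactly when it is black. Each point of $\D Y\cap N_1$ is within $\delta$ of a white point, so it lies on the sphere about a bad point. Each such sphere meets boundedly many others, and at most one sheet of $\D N_1$. All these surfaces are quadrics in the projective model. So the surface $\D Y\cap N_1$ has bounded Betti numbers and boundedly many boundary circles.

Let $E^*$ be the union of $Y\cap N_1$ and the tubes whose boundary lies entirely in $Y$. Its frontier in $N_0$ is obtained from $\D Y\cap N_1$ by attaching proper subsurfaces of the tori bounding tubes along some of those circles. Hence some $C=C(k)\ge1$ bounds the number of bad points, the number of components of this frontier, and their first Betti numbers and $d_0$-diameters.

Now choose $0=t_0<t_1<\dots<t_n$, with $n$ large, so that
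$$d_0\big(Q\cup\tau[0,t_j],\,\tau[t_{j+1},\infty)\big)>C\qquad(0\le j<n).$$
Include $\tau(t_1),\dots,\tau(t_n)$ in the net, let $W$ be the union of the closed $\delta$-balls about these points, and take $E$ from Corollary \ref{bisect2}. Since $E$ bisects $W$, more than $C$ of these points lie in $E^*$ and more than $C$ do not. So for more than $C$ values of $j\ge1$, some frontier component meets $\tau[t_j,\infty)$ an odd number of times.

A component with this property that has even intersection with all of $\tau$ must also meet $\tau[0,t_j]$. By the choice of the $t_j$, each component can do this for at most one $j$. Thus some component has odd intersection with $\tau$ and meets $\tau[t_1,\infty)$. It misses $Q$, and is the required section.
\end{proof}

Order sections lexicographically by the pair $(-\chi,\text{genus})$. The least value of this pair can only increase when $K$ is enlarged, and it ranges over a finite set by Proposition \ref{exist}. Fix $K$ for which it is maximal. Call a section \emph{minimal} if it attains this least value, and \emph{taut} if it minimizes $-\chi$. There are minimal sections outside every compact set.

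Compressing a section in $O$, or capping off an inessential boundary curve, produces a surface with a component that is a section with smaller $-\chi$. So taut sections are $\pi_1$-injective in $O$, and their boundary curves are essential in the sleeves. Moreover,
\begin{equation}\label{noacc}
\begin{gathered}
\text{no essential non-peripheral loop on a minimal section}\\
\text{is homotopic in $O$ into a sleeve.}
\end{gathered}
\end{equation}
Otherwise the annulus theorem gives an embedded annulus from a non-peripheral simple curve to a sleeve. Surgery along it yields either a section with the same $\chi$ and smaller genus, or two surfaces with smaller $-\chi$, one of which is a section.

\medskip
\emph{For the rest of this section we assume that $e$ is not tame.} We first show that far minimal sections cannot be pulled back from $e$.

\begin{lemma}\label{stuck}
Let $S'$ be a minimal section, and let $N'\subset N$ be a connected open set in which $O_{S'}$ is contained $\pi_1$-injectively. Then for far minimal sections $S$, there is no homotopy of $S$ in $N'$ that keeps $\D S$ in the closed cusps and ends at a map missing the interior of $O_{S'}$.
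\end{lemma}

\begin{proof}
Suppose that $S\subset O_{S'}\setminus S'$ admits such a homotopy, and put $Y=O_{S'}\cap X_S$. Lift the homotopy to the cover of $N'$ corresponding to $\pi_1S$, starting at the homeomorphic lift $\hat S$. Over the interior of $O_{S'}$, its degree mod $2$ is locally constant off $\hat S$, changes across $\hat S$, and vanishes outside a compact set.

Since $O_S$ is connected and non-compact, the degree vanishes over $O_S$. It therefore equals $1$ on the component $\hat Y$ of the preimage of $Y$ adjacent to $\hat S$. It follows that $\hat Y$ is compact and contains no other lift of $S$. So $\hat Y\to Y$ is a homeomorphism and $\pi_1S\to\pi_1Y$ is onto. The manifold $Y$ is irreducible, since neither $K$ nor $O_S$ lies in a ball. By (P1) it is a product $S\times[0,1]$. By \eqref{noacc}, the annuli $Y\cap\D N_0$ are peripheral, so $Y$ is a product from $S$ to $S'$.

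If this happened for arbitrarily far $S$, then $O_{S'}$ would be exhausted by such products, and $e$ would be tame.
\end{proof}

\begin{lemma}\label{essential}
Far minimal sections are $\pi_1$-injective in $N$ and have no accidental parabolics.
\end{lemma}

\begin{proof}
Fix a minimal section $S_0$ and let $N'=N\setminus S_0$. This manifold is obtained by gluing the cusps to the components of $N_0\setminus S_0$ along $\pi_1$-injective surfaces. So $O_{S_0}\setminus S_0$ is $\pi_1$-injective in $N'$, and so is any minimal section $S$ in it. By \eqref{noacc}, no essential non-peripheral loop on $S$ is homotopic in $N'$ into a cusp.

Since $S_0\subset\inte CC(N)$, it lies in a compact barrier $B$: project the convex hull of a large finite part of the orbit of a point over $\inte CC(N)$. Let $B_1$ be the closed $1$-neighborhood of $B$, and take $R\supset N\setminus B_1$ from Lemma \ref{cat}. Let $H$ be the part of the cusps at depth at least some constant, chosen so that $d(H,B_1)>2$.

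Suppose that $S$ is far and violates the lemma. By the loop and annulus theorems, some essential non-peripheral simple curve $c\subset S$ is trivial or parabolic in $G$. A loop in $\bar R$ homotopic to $c$, of bounded length and far from $B$, would be homotopic in $N'$ to a point or into a cusp. So a minimizing sequence stays in a compact set, and $c$ is homotopic to a closed geodesic $c^*$ of $\bar R$. This geodesic meets $B_1$, because it is not a geodesic of $N$.

Push $\D S$ vertically into $\inte H$ and homotope $c$ to $c^*$. Then straighten a triangulation that has $c$ as an edge, one vertex on $c$ and one on each boundary curve. We obtain a map $f:S\to\bar R$ whose area is bounded independently of $S$. By convexity, $\D S$ stays in the cusps throughout, and $f(\D S)\subset\inte H$.

The function $h=d_0(\cdot,B_1)$ is $1$-Lipschitz and constant on tubes. The injectivity radius is bounded below outside $H$ and the tubes. By the coarea inequality there is $t\in[3,t_*]$, with $t_*$ independent of $S$, such that $\{h=t\}$ misses the tubes and meets $f(S)$ in a set whose length is much smaller than this lower bound. Cover the part of this set outside $\inte H$ by the interiors of finitely many closed balls of tiny total diameter. By merging balls that meet, we may take them to be disjoint. Enlarge $H$ by less than $1$ so that its boundary misses them, and let $\Xi$ be the union of $H$ and the balls. Then $\Xi$ misses $B_1$, and its components lift to convex sets in the universal cover of $\bar R$.

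Choose a compact subsurface $S_\Xi\subset f^{-1}(\Xi)$ that is a neighborhood of $\D S\cup f^{-1}\{h=t\}$. Every loop in $S_\Xi$ is trivial or peripheral in $S$. So the closure $S^*$ of some component of $S\setminus S_\Xi$ has a complement consisting of discs and boundary collars.

The curve $c$ meets $S^*$. Each arc of $c$ outside $S^*$ is homotopic, relative to its endpoints, into $\D S^*$. Its image is a geodesic, so by convexity it lies in $\Xi$. Since $c^*$ meets $B_1$, it follows that $f(S^*)$ meets $B_1$. Thus $h<t$ on $f(S^*)$.

Next we push the discs and collars into $\Xi$, relative to their boundaries, by nearest point projection in the universal cover. For a collar we need its two boundary lines to lift to the same horoball. The two horoballs in question are invariant under one deck transformation, which has arbitrarily small displacement in each. Displacement is convex, so they are joined by a geodesic along which it is tiny. As the corresponding element of $G$ is parabolic, this geodesic projects into $H$. The horoballs therefore coincide.

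We have homotoped $S$ in $N'$ into the union of the cusps and the compact set $\{h\le t_*+1\}$. For far $S$ this contradicts Lemma \ref{stuck}, applied to a minimal section $S'$ beyond that compact set.
\end{proof}

If $S'$ is a minimal section as in Lemma \ref{essential}, then Lemma \ref{stuck} applies with $N'=N$. Since horoballs are convex, straight-line homotopies give:

\begin{cor}\label{stuck2}
Given such an $S'$, far minimal sections $S$ are not homotopic in $N$ to any map that sends $\D S$ into the closed cusps and misses the interior of $O_{S'}$. In particular, they are not homotopic into $S'$.\qed
\end{cor}

Below we use that a $\pi_1$-injective map between compact surfaces of negative Euler characteristic, taking peripheral loops to peripheral loops, is homotopic to a finite covering.

\begin{lemma}\label{gf}
Far taut sections $T$ are $\pi_1$-injective in $N$, and $G_T$ is geometrically finite.
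\end{lemma}

\begin{proof}
Choose disjoint minimal sections $S'$ and $S''\subset O_{S'}$ as in Lemma \ref{essential}, with $S''$ not homotopic into $S'$. Let $T\subset O_{S''}\setminus S''$ be taut. It is $\pi_1$-injective in $O_{S'}$, hence in $N$. Suppose that $G_T$ is geometrically infinite, and take $P$ and $\Sigma$ from Theorem \ref{covering}. Since $e$ is not tame, we may assume that $\Sigma\times[0,\infty)$ misses $\tau\cup S'\cup T$. In the tree dual to the preimage of $S'\cup T\cup\Sigma$, the group $G_P$ fixes a segment from a lift of $\Sigma$ to a lift of $T$.

Suppose that this segment contains a lift of $S'$. Then $P$ is homotopic into $S'$, and also into $S''$, which separates $S'$ from $T$. Neither surface has accidental parabolics, so both maps are homotopic to coverings. They have degree one, because $|\chi(P)|\le|\chi(T)|=|\chi(S')|=|\chi(S'')|$. Hence $S''$ is homotopic into $S'$, a contradiction.

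Therefore $\Sigma$ and $T$ lie in the boundary of one complementary piece $Y\subset O_{S'}$, and a finite cover of $\Sigma$ is homotopic in $Y$ into $T$. Let $\Sigma\times[0,1]\subset Y$ be given by (P2). Replace the subsurface $\Sigma\times1$ of $T$ by $\D\Sigma\times[0,1]$. The resulting surface in $O$ is homologous mod $2$ to $T+\Sigma$, so it has odd intersection with $\tau$. It has smaller $-\chi$ than $T$, and no component is a disc or a sphere. One of its components contradicts the tautness of $T$.
\end{proof}

\begin{lemma}\label{hull}
For every compact $Q\subset N_0$, far minimal sections $S$ satisfy $\hull(O_S)\cap Q=\emptyset$.
\end{lemma}

\begin{proof}
Choose $S'$ as in Lemma \ref{essential} with $Q\subset X:=X_{S'}$. For far $S$, the group $G_S$ is quasi-Fuchsian by the last two lemmas. Let $\hat N=\BH^3/G_S$. The homeomorphic lift $\hat S$ separates the two ends of $\hat N_0\cong S\times\mathbb R$. Call the side of $\hat S$ that locally covers $X_S$ the \emph{inner} side, and let $D\subset\Omega(G_S)$ be the disc corresponding to the inner end.

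The two sides of $CC(\hat N)$ are hyperbolic surfaces of finite area, mapped to $N$ by $1$-Lipschitz maps in the homotopy class of $S$. Their cusps go into cusps and, as there are no accidental parabolics, their other thin parts go into tubes. So the images of their non-cuspidal parts have $d_0$-diameter bounded independently of $S$. If such an image meets $X$, its intersection with $O_{S'}$ lies in a fixed compact set. Corollary \ref{stuck2}, applied to a section beyond that set, excludes this for far $S$.

Let $\hat X$ be a component of the preimage of $X$ on the inner side of $\hat S$. We have just seen that it misses the frontier of $CC(\hat N)$. If it were compact, a finite cover of $S'$ would be properly and incompressibly embedded in $S\times\mathbb R$. That cover would be isotopic to a level surface, and $S$ would be homotopic into $S'$. So $\hat X$ is non-compact and accumulates on the inner end. Hence it lies in the component of $\hat N\setminus CC(\hat N)$ facing $D$.

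Finally, let $\tilde O\subset\BH^3$ be any lift of $O_S$, and let $y$ be any point over $X$. After conjugating, $G_S$ is the stabilizer of the frontier component of $\tilde O$ that separates it from $y$. By the above, $y$ lies in an open half-space bounded at infinity by a round disc in $D$. On the other hand $\tilde O$ projects to the outer side of $\hat S$, so the limit set of its stabilizer misses $D$. Thus $y$ is not in the convex hull of that limit set.
\end{proof}

\section{Closed surfaces}\label{sec:closed}

Sections with boundary do not give splittings of the groups $G_i$. We close them up by tubing, in the spirit of Cooper--Long \cite{CL}.

\begin{prop}\label{closed}
Let $e$ be as in section \ref{sec:sections} and not tame. There are disjoint, closed, connected, orientable, $\pi_1$-injective surfaces $F_1,F_2,\ldots\subset\inte N_0$ of genus at least two such that:
\begin{enumerate}
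\item the groups $G_{F_j}$ are geometrically finite, and the sets $\hull(F_j)$ are at distance more than $10$ from each other;
\item if a parabolic element of $G$ stabilizes a lift $\tilde F_j$, then its cusp has rank one, and its horoball is joined to $\tilde F_j$ by a path missing all lifts of the other surfaces $F_l$.
\end{enumerate}
\end{prop}

\begin{proof}
We first find one such surface $F$, with $G_F$ geometrically finite, in any given neighborhood of $e$. If there are no sleeves, a far minimal section will do. Otherwise, a far minimal section meets each sleeve in an odd number of circles. Join the first to the second, the third to the fourth, and so on, by annuli in the sleeve, and push these annuli into the interior. This gives a far taut section that meets each sleeve once.

By Lemmas \ref{gf} and \ref{hull} we can choose three disjoint such sections $T,T',T''$, in this order, that are $\pi_1$-injective and have disjoint compact hulls. Let $F$ be the boundary of $O_T\cap X_{T''}$. It consists of $T$, $T''$ and one annulus in each sleeve.

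The tree $\CT_F$ dual to the curves $\D T'\subset F$ maps equivariantly to the tree dual to $T'\subset N_0$. Suppose that two adjacent edges have the same image. Then two boundary lines of a lift of $T$, say, lie on horospheres met by a single lift of $T'$. These horospheres are distinct, because distinct peripheral subgroups of $\pi_1T$ do not commute. The geodesic joining their centers gives a point of $\hull(T)\cap\hull(T')$, which is impossible. So the map of trees is injective. The kernel of $\pi_1F\to G$ therefore acts trivially on $\CT_F$. It lies in $\pi_1T$, and so it is trivial.

If $G_F$ were geometrically infinite, Theorem \ref{covering} would give $P\subset F$ with non-compact hull that is homotopic off $T'$. Then $G_P$ would fix a vertex of $\CT_F$, and $\hull(P)$ would lie in $\hull(T)$ or $\hull(T'')$. These sets are compact, so $G_F$ is geometrically finite. We push $F$ slightly into $\inte N_0$.

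Now choose alternately far minimal sections $S_j$ and surfaces $F_j$, with $F_j$ in the interior of $Y_j=O_{S_j}\cap X_{S_{j+1}}$. Since $\hull(F_j)\subset\hull(O_{S_j})$, Lemma \ref{hull} lets us arrange (1).

For (2), let $g$ be a parabolic stabilizing $\tilde F_j$, and hence the lift $\tilde Y_j$ containing it. If the horosphere of $g$ missed $\tilde Y_j$, then $g$ would stabilize the frontier component of $\tilde Y_j$ separating the two. It would then be an accidental parabolic of $S_j$ or $S_{j+1}$. So the horosphere meets $\tilde Y_j$. Its projection contains a sleeve, and the path can be taken in $\tilde Y_j$.
\end{proof}

Fix $n$. The parabolics of $G_{F_1},\dots,G_{F_n}$ lie in finitely many cusps of $N$, all of rank one. A generator $c$ of such a cusp is a limit of loxodromics $c_i\in G_i$. Let $\BT_i\subset M_i$ be the union of the tubes of all these $c_i$. The lengths of their cores tend to zero, so every accumulation point of the sets $\phi_i^{-1}(\BT_i)$ lies in a closed cusp. In particular, $\BT_i$ misses the surfaces $\phi_i(F_j)$ for large $i$. Let $Q_j$ be the closed $3$-neighborhood of $\hull(F_j)$.

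\begin{lemma}\label{stable}
The following holds for all large $i$ and all $j\le n$. If a loop $\gamma$ in $F_j$ is loxodromic in $G$, then $\phi_i(\gamma)$ is homotopic to a closed geodesic that meets $\phi_i(Q_j)$ and lies in $\phi_i(Q_j)\cup\BT_i$. Moreover, $\phi_i(F_j)$ is $\pi_1$-injective in $M_i$.
\end{lemma}

\begin{proof}
Let $c$ be one of the generators above, with fixed point $\xi$. We claim that $c_i^mq\to\xi$ as $i,|m|\to\infty$, uniformly for $q$ in a compact subset of $\BH^3$. If a sequence $c_i^{m_i}$ with $|m_i|\to\infty$ were bounded, it would subconverge to an element of $G$ commuting with $c$. Since the cusp has rank one, this element is some $c^l$. Then $c_i^{m_i-l}$ tends to the identity, so it is eventually trivial, which is absurd. Hence $c_i^mq$ leaves every compact set. The displacement of $c_i$ is bounded along $[q,c_i^mq]$ by convexity, so every limiting ray ends at $\xi$. This proves the claim.

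Let $\gamma^*$ be the geodesic of $\gamma$ in $N$. Consider its maximal subarcs at depth at least $1$ in the cusps, and call them \emph{long} if they have length more than $L$. For large $L$, geometric finiteness implies that the long arcs come from cusps of $\BH^3/G_{F_j}$. They lift to segments $[p,c^mq]$, where $p,q$ lie in a fixed compact subset of a horosphere and $|m|$ is large. Homotope the long arcs into the corresponding compact horospherical annuli. The resulting loop lifts to a compact core of $\BH^3/G_{F_j}$ that does not depend on $\gamma$, and is homotopic there to $\gamma$. So we may apply $\phi_i$ to it for all large $i$. After doing so, replace the image of each horospherical arc by the homotopic geodesic segment.

Choose first $L$ and then $i$ large. By the claim, the new segments are long, and at their endpoints they have almost the same directions as the original arcs. So we obtain a loop homotopic to $\phi_i(\gamma)$ whose curvature is tiny and whose corners are at least $1$ apart, with angles close to $\pi$. Such a loop is homotopic to a closed geodesic at Hausdorff distance at most $\frac1{10}$ from it.

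The points of $\gamma^*$ at depth at most $1$ are within distance $2$ of $\gamma^*\cap N_0$, which is a non-empty subset of $\hull(F_j)$. Along the remaining part of the new loop, a conjugate of some $c_i$ has displacement at most $\epsilon/2$; on the new segments this follows from convexity. The $\frac1{10}$-neighborhood of that part therefore lies in $\BT_i$. This proves the first assertion. Parabolic loops are sent to nontrivial powers of conjugates of the $c_i$, so the second assertion follows.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{ends}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{ends}]
A product neighborhood meets only finitely many components of $\D N_0$. Conversely, let $e$ be an end with a neighborhood meeting finitely many of them. By Corollary \ref{dichotomy} we may assume that $e$ is as in section \ref{sec:sections}. If $e$ has a product neighborhood $\Sigma\times[0,\infty)$, then the far sections given by Proposition \ref{exist} project to $\Sigma$ with odd degree. Hence $|\chi(\Sigma)|\le C(k)$.

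Suppose then that $e$ is not tame. Let $n=13k+1$, take $F_1,\dots,F_n$ from Proposition \ref{closed}, and fix a large $i$. By Lemma \ref{stable}, the surfaces $F_j'=\phi_i(F_j)$ are $\pi_1$-injective. The group $G_i$ acts on the dual tree without inversions, with nontrivial edge stabilizers and with $n$ orbits of edges.

\begin{claim}
A segment fixed by a nontrivial $g\in G_i$ meets at most two orbits of edges.
\end{claim}

Suppose first that the closed geodesic of $g$ is not a core of $\BT_i$. Whenever $g$ stabilizes a lift of $F_j'$, it then comes from a loxodromic element of $G_{F_j}$. By Lemma \ref{stable}, the part of its geodesic outside $\BT_i$, which is non-empty, lies in $\phi_i(Q_j)$. These sets are disjoint, so $g$ determines $j$.

Suppose next that the geodesic is a core of $\BT_i$. It is then too short to meet any $\phi_i(Q_j)$. So whenever $g$ stabilizes a lift of $F_j'$, it comes from a parabolic element of $G_{F_j}$. This group has finitely many conjugacy classes of maximal parabolic subgroups. Apply $\phi_i$ to the corresponding paths from Proposition \ref{closed}(2), prolonged into the cusps. We see that the given lift is joined to the tube about the axis of $g$ by a path crossing only lifts of $F_j'$. Thus a lift of $F_j'$ and a lift of $F_l'$, both stabilized by $g$, can be separated only by lifts of these two surfaces. This proves the claim.

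By Proposition \ref{access} below, some invariant subtree contains at most $12k$ orbits of edges. If it omits the orbit of $F_j'$, then $F_j'$ bounds a submanifold $V_j\subset M_i$ with $\pi_1V_j=\pi_1F_j'$. By the first case of the claim, $V_j$ contains no other surface $F_l'$. So the $V_j$ are disjoint. They are non-compact, since $F_j'\to V_j$ is a homotopy equivalence and $F_j'$ is therefore not null-homologous in $V_j$.

Hence $M_i$ has at least $k+1$ ends. But the boundary of a compact core of $M_i$ contains no spheres and has total genus at most $b_1(M_i)\le k$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $N$ has finitely many cusps, every end of $N_0$ is tame by Theorem \ref{ends}. Tame ends are isolated and the space of ends is compact, so there are finitely many of them. Thus $N_0$ deformation retracts to a compact submanifold, and $G$ is finitely generated. Conversely, a finitely generated Kleinian group has finitely many cusps by \cite{Sullivan}.
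\end{proof}

\appendix
\section{Accessibility}

The theorems of Sela \cite{Sela} and Weidmann \cite{Weidmann} assume a bound on the length of fixed segments, whereas we only control the number of orbits that they meet. We prove the variant we need by adapting to trees the carrier graph arguments of White \cite{White} and Souto \cite{Souto}.

\begin{prop}\label{access}
Let a group $\Gamma$ of rank at most $k$ act without inversions on a simplicial tree $\CT$, with nontrivial edge stabilizers. Suppose that every segment fixed by a nontrivial element meets at most $\kappa$ orbits of edges. Then some invariant subtree has at most $6\kappa k$ orbits of edges.
\end{prop}

\begin{proof}
Consider connected graphs $X$ with a free $\Gamma$-action such that $X/\Gamma$ is finite with first Betti number at most $k$, together with equivariant maps $X\to\CT$ sending vertices to vertices and edges to possibly degenerate segments. A Cayley graph provides an example. Choose one that minimizes the total length of these segments, summed over orbits of edges, and then minimizes the number of orbits. There are at most $3k$ orbits of edges.

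Given a set $\mathcal E$ of orbits of edges of $\CT$, collapse them to obtain a tree $\bar\CT$. Let $\bar X$ be obtained from $X$ by collapsing the edges that map to points of $\bar\CT$.

\begin{claim}
Let $a\ne b$ be oriented edges of $\bar X$ with the same initial vertex. If their images in $\bar\CT$ begin with the same edge $\varepsilon$, then $b=ga$ for some $g\ne1$. In particular, $g$ fixes the common initial segment of the images.
\end{claim}

Suppose that $b\notin\Gamma a$. In $X$, let $a'$ and $b'$ be the initial subarcs of $a$ and $b$ that end just after traversing $\varepsilon$. The orbits of their interiors are disjoint; if $b$ is the reverse of a translate of $a$, this is because there are no inversions. Equivariantly delete $b'$, and attach the rest of $b$, possibly an edge of length zero, to the endpoint of $a'$. The graph stays connected, because the initial vertices of $a$ and $b$ are joined by collapsed edges. The Euler characteristic of the quotient is unchanged and the length has decreased. This contradiction proves the claim.

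Start with $\mathcal E=\emptyset$. As long as the image of some edge of $\bar X$ meets at most $2\kappa$ orbits, add these orbits to $\mathcal E$. This stops after at most $3k$ steps, so $|\mathcal E|\le6\kappa k$.

Suppose that $\bar X$ still has an edge. The image of each edge $a$ then contains an edge $\mu(a)$ lying in no initial or terminal segment fixed by a nontrivial element. Choose $\mu$ equivariantly. By the claim, the edges $\mu(a)$ survive when the image of a path without backtracking in $\bar X$ is reduced. Hence $\mu$ is injective. But a nontrivial element $g$ fixing $\mu(a)$ satisfies $\mu(ga)=\mu(a)$ and $ga\neq a$, a contradiction. So $\bar X$ is a point, and the image of $X$ is an invariant subtree whose edge orbits all belong to $\mathcal E$.
\end{proof}

\end{document}
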